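\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lem}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newcommand{\eop}{\hfill$\Box$\par\medskip}
\newenvironment{proof}{\medskip\noindent{\bf Proof:\enspace}}{\eop}
\newcommand{\bF}{{\bf F}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bC}{{\bf C}}
\newcommand{\Qab}{{\bf Q}^{\rm ab}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\cX}{{\cal X}}

\begin{document}
\title{A Class of Association Schemes\\ with Non-cyclotomic Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct symmetric association schemes whose eigenvalues lie in no cyclotomic field. This answers a question of Norton and of Bannai and Ito in the negative. The eigenvalues are roots of equations given by Dickson polynomials.
\end{abstract}

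\section{Introduction}

Let $\Omega$ be a finite set, and let $R_0,\ldots,R_d$ be nonempty relations that partition $\Omega\times\Omega$. We identify a relation with its $(0,1)$ adjacency matrix. The relations form a {\it commutative association scheme} with $d$ classes if $R_0=I$, the set of the $R_i$ is closed under transposition, and the $R_i$ span a commutative algebra, called the {\it Bose--Mesner algebra}. The scheme is {\it symmetric} if every $R_i$ is symmetric. The eigenvalues of the $R_i$ generate a Galois extension $K$ of $\bQ$, the {\it splitting field} of the scheme. See \cite{bi} and \cite{mt} for the general theory.

Write $\Qab$ for the union of all cyclotomic fields. By the Kronecker--Weber theorem, $K\subset\Qab$ if and only if $\Gal(K/\bQ)$ is abelian. This holds whenever the $R_i$ are the orbits of a permutation group on pairs, since the eigenvalues are then rational combinations of character values. It also holds for all translation schemes. The following question was raised by Norton in 1980 (see \cite{hm}) and appears in the book of Bannai and Ito \cite[Section II.7]{bi}; see also \cite{mt}.

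\begin{quote}
Is the splitting field of every commutative association scheme contained in a cyclotomic field?
\end{quote}

\noindent The main general result in its favor is due to Munemasa \cite{mu}.

\begin{teor}\label{mune}
Let $K$ be the splitting field of a commutative association scheme, and let $L$ be the subfield generated by the Krein parameters. Then $\Gal(K/L)$ is central in $\Gal(K/\bQ)$. In particular, $K\subset\Qab$ if the Krein parameters are rational.
\end{teor}

Herman and Maleki \cite{hm} showed that the answer is yes for schemes with at most three classes and for nonsymmetric schemes with four. They also found feasible parameter sets with non-cyclotomic eigenvalues. To our knowledge, no scheme with such eigenvalues has been constructed before.

In this note we show that the answer is no, even for symmetric schemes. Our first result is an explicit example. Put $(e_0,e_1,e_2)=(1,1,-2)$. Let $\Gamma$ be the graph on the $168$ vertices $\bZ_3\times\bF_8\times\bF_8^*$ whose edges are
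\[ (i,\,x,\,u)\ \sim\ \bigl(i+1,\ x',\ u(x'-x)^{e_i}\bigr),\qquad x'\neq x. \]

\begin{teor}\label{main1}
The adjacency matrix of $\Gamma$ generates the Bose--Mesner algebra of a symmetric association scheme with seven classes. The splitting field of this scheme is the splitting field of $Y^3-6Y+2$. It has Galois group $S_3$, and so lies in no cyclotomic field.
\end{teor}

The failure of $K$ to be cyclotomic is measured by $\Gal(K/K\cap\Qab)$, which is the commutator subgroup of $\Gal(K/\bQ)$. Our second result shows that this group can be arbitrarily large.

\begin{teor}\label{main2}
For every finite abelian group $A$ there is a symmetric association scheme, with splitting field $K$, such that $A$ is a homomorphic image of the commutator subgroup of $\Gal(K/\bQ)$.
\end{teor}

Our starting point was the work of Hollmann and Xiang \cite{hx1}, \cite{hx2}. They used permutation polynomials related to Dickson polynomials to study a fusion, by the Frobenius map, of a scheme afforded by ${\rm PGL}(2,2^m)$. That fusion again comes from a group, so its eigenvalues are cyclotomic. We fuse instead by a symmetry of the intersection numbers that no permutation of the points induces. Fusions of this kind are a known tool \cite{kmpwz}, and so are weights \cite{hi} and linked systems \cite{dmm}, which our construction resembles. The new point is that $m$ copies of a scheme can be linked in a cycle in such a way that the fusion has $m$-th roots of products of Jacobi sums among its eigenvalues.

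In Section 2 we construct the schemes and relate their eigenvalues to Dickson polynomials. In Section 3 we prove Theorems~\ref{main1} and~\ref{main2}.

\section{Relating the Schemes to Dickson Polynomials}

We recognize association schemes by counting eigenspaces.

\begin{lem}\label{count}
Let $R_0=I,R_1,\ldots,R_d$ be nonempty relations that partition $\Omega\times\Omega$ and form a set closed under transposition. Suppose that $\bC^\Omega$ is a direct sum of $d+1$ subspaces, on each of which every $R_i$ acts as a scalar. Then the $R_i$ form a commutative association scheme.
\end{lem}

\begin{proof}
The operators that act as scalars on the given subspaces form a commutative algebra of dimension at most $d+1$. It contains the $d+1$ linearly independent matrices $R_i$, so it equals their span.
\end{proof}

Throughout the note, $n>1$ is odd, $q\equiv1\pmod n$ is a prime power, and $\log:\bF_q^*\to\bZ_n$ is a surjective homomorphism. Since $n$ is odd, $\log(-1)=0$. Let $\psi$ be the canonical additive character of $\bF_q$. For a nontrivial character $\chi$ of $\bZ_n$, define the Gauss sum
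\[ g(\chi)=\sum_{z\in\bF_q^*}\chi(\log z)\psi(z). \]
It satisfies $\overline{g(\chi)}=g(\chi^{-1})$ and $g(\chi)g(\chi^{-1})=q$.

Let $m\geq3$ and $s\geq1$, and write $[s]=\{1,\ldots,s\}$ and $Q=q^s$. Let $a=(a_{it})$ be a matrix over $\bZ_n$, with rows indexed by $\bZ_m$ and columns by $[s]$, such that $a_{jt}-a_{it}$ is a unit of $\bZ_n$ whenever $i\neq j$. For $\chi\neq1$ and $i\neq j$ put
\[ G_\chi(i,j)=\prod_{t=1}^s g\bigl(\chi^{a_{jt}-a_{it}}\bigr),\qquad
H_\chi=\prod_{i\in\bZ_m}G_\chi(i,i+1). \]
Then $G_\chi(i,j)G_\chi(j,i)=Q$ and $|H_\chi|=Q^{m/2}$. We call $a$ {\it admissible} if, for every $\chi\neq1$ and all distinct $i,j,k$, the product
\begin{equation}\label{triple}
G_\chi(i,j)\,G_\chi(j,k)\,G_\chi(k,i)
\end{equation}
is unchanged when $(i,j,k)$ is replaced by $(i+1,j+1,k+1)$. For $m=3$ this replacement only permutes the three factors, so admissibility is automatic.

Let $\Omega=\bZ_m\times\bF_q^s\times\bZ_n$. For a pair $\bigl((i,x,u),(j,x',u')\bigr)$ of points, put $Z=\{t\in[s]\mid x_t=x'_t\}$. We partition the pairs into the following relations, where $c\in\bZ_n$, $k\in\bZ_m\setminus\{0\}$ and $T\subseteq[s]$:
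\[
\begin{array}{lll}
A_{T,c}: & j=i, & Z=T,\quad u'-u=c;\\[1mm]
B_{k,T}\ (T\neq\emptyset): & j=i+k, & Z=T;\\[1mm]
C_{k,c}: & j=i+k, & Z=\emptyset,\quad u'-u=c+\sum_{t}(a_{jt}-a_{it})\log(x'_t-x_t).
\end{array}
\]
All of them are nonempty, and $A_{[s],0}=I$. Their transposes are $A_{T,-c}$, $B_{-k,T}$ and $C_{-k,-c}$, respectively. The number of relations is
\begin{equation}\label{rank}
n2^s+(m-1)(2^s-1+n).
\end{equation}
For $T,U\subseteq[s]$, let $\kappa_T(U)$ be the product over all $t\notin T$ of $-1$ (if $t\in U$) or $q-1$ (if $t\notin U$).

\begin{prop}\label{scheme}
If $a$ is admissible, then the relations above form a commutative association scheme $\cX$. Its eigenspaces are as follows.\\
{\em (i)} For each $U\subseteq[s]$ and each $\omega$ with $\omega^m=1$, there is one of dimension $(q-1)^{|U|}$. On it, $A_{T,c}$, $B_{k,T}$ and $C_{k,c}$ act as $\kappa_T(U)$, $n\omega^k\kappa_T(U)$ and $\omega^k\kappa_\emptyset(U)$, respectively.\\
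{\em (ii)} For each $\chi\neq1$ and each $U\neq[s]$, there is one of dimension $m(q-1)^{|U|}$. On it, $A_{T,c}$ acts as $\chi(c)\kappa_T(U)$, and all $B_{k,T}$ and $C_{k,c}$ act as $0$.\\
{\em (iii)} For each $\chi\neq1$ and each $\theta$ with $\theta^m=H_\chi$, there is one of dimension $(q-1)^s$. On it, $A_{T,c}$ acts as $\chi(c)\kappa_T([s])$, all $B_{k,T}$ act as $0$, and $C_{1,c}$ acts as $\chi(c)\theta$.
\end{prop}

\begin{proof}
Fix $\xi\in\bF_q^s$ and a character $\chi$ of $\bZ_n$, and put $U=\{t\mid\xi_t\neq0\}$. For $j\in\bZ_m$ define $v_j\in\bC^\Omega$ by
\[ v_j(i,x,u)=\delta_{ij}\,\psi(\xi\cdot x)\,\chi(u). \]
As $\xi$, $\chi$ and $j$ vary, these functions form a basis of $\bC^\Omega$. The sum of $\psi(\xi_tz)$ over $z\neq0$ is $-1$ for $t\in U$ and $q-1$ for $t\notin U$. Hence
\[ A_{T,c}v_j=\chi(c)\kappa_T(U)v_j. \]

\noindent{\bf Case 1.} $\chi=1$. In the same way we get $B_{k,T}v_j=n\kappa_T(U)v_{j-k}$ and $C_{k,c}v_j=\kappa_\emptyset(U)v_{j-k}$. So the vectors $\sum_j\omega^jv_j$ have the eigenvalues listed in (i).

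\medskip
Now let $\chi\neq1$. Then $B_{k,T}v_j=0$, because $u'$ is unrestricted in $B_{k,T}$. With $i=j-k$ and $z=x'_t-x_t$ in the $t$-th factor, we find
\begin{equation}\label{Cact}
C_{k,c}v_j=\chi(c)\prod_{t=1}^s\Bigl(\sum_{z\neq0}\chi^{a_{jt}-a_{it}}(\log z)\,\psi(\xi_tz)\Bigr)\,v_i.
\end{equation}
Each character $\chi^{a_{jt}-a_{it}}$ is nontrivial, since the exponent is a unit.

\medskip
\noindent{\bf Case 2.} $\chi\neq1$ and $U\neq[s]$. Some $\xi_t$ is zero, so the corresponding factor in (\ref{Cact}) vanishes. This gives (ii).

\medskip
\noindent{\bf Case 3.} $\chi\neq1$ and $U=[s]$. The $t$-th factor in (\ref{Cact}) equals $g(\chi^{a_{jt}-a_{it}})\,\chi^{a_{it}-a_{jt}}(\log\xi_t)$. Rescale the basis by putting $w_j=\bigl(\prod_t\chi^{a_{jt}}(\log\xi_t)\bigr)v_j$. On the span of the $w_j$ we then have $C_{k,c}=\chi(c)S_k$, where
\[ S_kw_j=G_\chi(j-k,j)\,w_{j-k}. \]
The matrix of $S_k$ in this basis does not depend on $\xi$. For $1\leq k\leq m-2$ and $i=j-k-1$,
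\[ S_1S_kw_j=\frac{G_\chi(i,i+1)\,G_\chi(i+1,j)}{G_\chi(i,j)}\,S_{k+1}w_j. \]
The fraction is $1/Q$ times the product (\ref{triple}) for the triple $(i,i+1,i+k+1)$. By admissibility it does not depend on $i$. So by induction $S_k$ is a scalar multiple of $S_1^k$, with a scalar depending only on $k$ and $\chi$.

Finally, $S_1$ is a weighted $m$-cycle with characteristic polynomial $X^m-H_\chi$. It therefore has one eigenvector for each root $\theta$. Letting $\xi$ vary, we obtain the subspaces in (iii), and every relation acts as a scalar on each of them.

\medskip
We have split $\bC^\Omega$ into $m2^s+(n-1)(2^s-1+m)$ subspaces. This number equals (\ref{rank}), so Lemma~\ref{count} applies.
\end{proof}

The symmetric matrices in the Bose--Mesner algebra of a commutative scheme form a subalgebra. So merging each relation of $\cX$ with its transpose gives a symmetric scheme $\cX^+$. Recall that the {\it Dickson polynomial} $D_m(X,b)$ is determined by the identity
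\[ D_m(W+b/W,\,b)=W^m+(b/W)^m. \]

\begin{prop}\label{dickson}
Let $a$ be admissible, let $\chi\neq1$, and let $K$ be the splitting field of $\cX^+$.\\
{\em (i)} Every root of $D_m(X,Q)-(H_\chi+\overline{H_\chi})$ is an eigenvalue of $\cX^+$.\\
{\em (ii)} The field $K\Qab$ contains all $m$-th roots of $H_\chi$.
\end{prop}

\begin{proof}
Let $\theta^m=H_\chi$. The matrix $C_{1,c}$ commutes with its transpose, so it is normal. Hence the relation $C_{1,c}+C_{1,c}^{\top}$ of $\cX^+$ acts as $\chi(c)\theta+\overline{\chi(c)\theta}$ on the corresponding eigenspace of type (iii). Since $|\theta|^2=Q$, we have $\bar\theta=Q/\theta$.

For $c=0$ we obtain the eigenvalues $\theta+Q/\theta$. As $\theta$ varies, these are the roots of the polynomial in (i).

For (ii), put $\zeta=\chi(1)$, so that $\zeta\neq\bar\zeta$. The field $K$ contains both $\theta+\bar\theta$ and $\zeta\theta+\bar\zeta\bar\theta$, and therefore $\theta\in K(\zeta)$.
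\end{proof}

\section{Proofs of the Main Theorems}

Theorem~\ref{main2} requires two lemmas. The first supplies admissible matrices for every $m$. For $n\geq5$ prime and $\chi\neq1$, define
\[ \beta_\chi=\frac{g(\chi^2)^2}{g(\chi)\,g(\chi^3)}. \]

\begin{lem}\label{matrix}
Let $m\geq3$, and let $n>m+1$ be prime. There is an admissible matrix with $s=2m(m-1)$ columns for which $H_\chi=q^{ms/2}\beta_\chi^{\,m-2}$ for all $\chi\neq1$.
\end{lem}

\begin{proof}
Number the rows $0,\ldots,m-1$, and fix $i<j$. Let $h(b,b')$ be the column that has $b$ in row $i$, has $b'$ in row $j$, and has $4,5,\ldots,m+1$, in this order, in the remaining rows. Attach to the pair $\{i,j\}$ the four columns
\[ h(0,2),\qquad h(1,3),\qquad -h(1,2),\qquad -h(0,3). \]
In each of them the entries are distinct modulo $n$. Let $a$ consist of all these columns, for all pairs $\{i,j\}$.

Consider the differences between two given rows in the four columns attached to $\{i,j\}$. If the two rows are not $i$ and $j$, the differences form two pairs of opposite elements. They then contribute the factor $q^2$ to $G_\chi$. Subtracting row $i$ from row $j$ gives the differences $2,2,-1,-3$, which contribute
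\[ g(\chi^2)^2g(\chi^{-1})g(\chi^{-3})=q^2\beta_\chi. \]
Hence $G_\chi(i,j)=q^{s/2}\beta_\chi$ and $G_\chi(j,i)=q^{s/2}\beta_\chi^{-1}$ whenever $i<j$.

It follows that (\ref{triple}) equals $q^{3s/2}\beta_\chi$ if $i,j,k$ are in cyclic order, and $q^{3s/2}\beta_\chi^{-1}$ otherwise. Adding $1$ modulo $m$ preserves cyclic order, so $a$ is admissible. In $H_\chi$ the factor $\beta_\chi$ occurs $m-1$ times and $\beta_\chi^{-1}$ occurs once.
\end{proof}

The second lemma uses Stickelberger's factorization of Jacobi sums (see \cite[Chapter 11]{bew}). Let $q=p$ and $n$ be primes with $p\equiv1\pmod n$, and fix $\chi\neq1$. If $b$, $b'$ and $b+b'$ are nonzero modulo $n$, the Jacobi sum
\[ J(b,b')=g(\chi^b)g(\chi^{b'})/g(\chi^{b+b'}) \]
lies in $\bZ[\zeta_n]$ and is a unit at all primes not above $p$. The primes above $p$ can be labelled $P_1,\ldots,P_{n-1}$ so that, for all such $b,b'$, the valuation of $J(b,b')$ at $P_c$ is
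\begin{equation}\label{stick}
\langle bc/n\rangle+\langle b'c/n\rangle-\langle(b+b')c/n\rangle.
\end{equation}
Here $\langle\cdot\rangle$ denotes the fractional part.

\begin{lem}\label{kummer}
Let $M\geq2$, let $n>2M+1$ be prime, and let $p_1,\ldots,p_r$ be distinct primes congruent to $1$ modulo $n$. Let $\beta_i$ be the number $\beta_\chi$ for $q=p_i$ and some $\chi\neq1$. Then
\[ \Gal\bigl(\Qab(\beta_1^{1/M},\ldots,\beta_r^{1/M})/\Qab\bigr)\cong(\bZ_M)^r. \]
\end{lem}

\begin{proof}
We have $\beta_i=J(2,2)/J(1,3)\in\bQ(\zeta_n)$, and this is a unit at all primes not above $p_i$. By (\ref{stick}), its valuation at the prime $P_c$ above $p_i$ is
\[ 2\langle2c/n\rangle-\langle c/n\rangle-\langle3c/n\rangle. \]
This equals $0$ for $c=1$, and $1$ for $c=(n-1)/2$.

By Kummer theory, it suffices to show that $\prod\beta_i^{f_i}$ is an $M$-th power in $\Qab$ only when $M$ divides every $f_i$. Suppose otherwise. Divide $M$ and the $f_i$ by their greatest common divisor, which is harmless because $\Qab$ contains all roots of unity. We obtain a prime $\ell$ dividing $M$, an element $z\in\Qab$, and a relation
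\[ z^\ell=\gamma=\prod_i\beta_i^{f_i} \]
in which some exponent, say $f_1$, is not divisible by $\ell$.

The field $E=\bQ(\zeta_n,z)$ is abelian over $\bQ$, so all its primes above $p_1$ have the same ramification index. The valuation of $\gamma$ at the prime $P_{(n-1)/2}$ above $p_1$ is $f_1$, so this prime ramifies in $E$. On the other hand, $\gamma$ is a unit at $P_1$ and $p_1\neq\ell$, so $P_1$ is unramified in $E$. Since $p_1$ is unramified in $\bQ(\zeta_n)$, this is a contradiction.
\end{proof}

We can now prove the two main theorems.

\medskip
\noindent{\bf Proof of Theorem~\ref{main1}.} Take $q=8$, $n=7$, $m=3$ and $s=1$, with the column $a=(0,1,2)^\top$. It is admissible because $m=3$. Let $\log$ be the logarithm to the base $\alpha$, where $\alpha^3+\alpha+1=0$. Identifying $\bF_8^*$ with $\bZ_7$ by $\log$, we see that $\Gamma$ is the relation $C_{1,0}+C_{1,0}^\top$.

Let $\chi\neq1$. The nonzero elements of trace $0$ in $\bF_8$ are $\alpha,\alpha^2,\alpha^4$. Hence $g(\chi)=g(\chi^2)=2\eta$, where
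\[ \eta=\chi(1)+\chi(2)+\chi(4),\qquad \eta+\bar\eta=-1,\qquad \eta\bar\eta=2. \]
Thus $H_\chi=g(\chi)^2g(\chi^{-2})=16\eta$. Write a cube root of $H_\chi$ as $\theta=2\tau$, so that $\tau^3=2\eta$ and $\tau\bar\tau=2$. Then $y=\tau+\bar\tau$ satisfies
\[ y^3-6y=D_3(y,2)=2\eta+2\bar\eta=-2. \]
For each $\chi\neq1$, the three choices of $\theta$ give the three roots $y_1,y_2,y_3$ of $Y^3-6Y+2$.

We now fuse the relations of $\cX^+$ by the map $c\mapsto2c$, which is induced by the Frobenius map of $\bF_8$. With $C_c=C_{1,c}+C_{1,c}^\top$, put
\[
\begin{array}{llll}
R_0=I, & R_1=\sum_{c\neq0}A_{\{1\},c}, & R_2=A_{\emptyset,0}, & R_3=\sum_{c\neq0}A_{\emptyset,c},\\[1mm]
R_4=B_{1,\{1\}}+B_{2,\{1\}}, & R_5=C_0, & R_6=C_1+C_2+C_4, & R_7=C_3+C_5+C_6.
\end{array}
\]
On an eigenspace of type (iii), $R_5$ acts as $2y$, and $R_6$ acts as
\[ \eta\theta+\overline{\eta\theta}=\tau^4+\bar\tau^4=D_4(y,2)=y^4-8y^2+8=8-2y-2y^2. \]
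Moreover $R_5+R_6+R_7$ acts as $0$ there. The other eigenvalues can be read off from Proposition~\ref{scheme}. In the following table, the first four rows come from type (i) and the fifth from type (ii). The last row stands for three rows, $i=1,2,3$.
\[
\begin{array}{c|rrrrrccc}
\mbox{dimension} & R_0 & R_1 & R_2 & R_3 & R_4 & R_5 & R_6 & R_7\\ \hline
1 & 1 & 6 & 7 & 42 & 14 & 14 & 42 & 42\\
2 & 1 & 6 & 7 & 42 & -7 & -7 & -21 & -21\\
7 & 1 & 6 & -1 & -6 & 14 & -2 & -6 & -6\\
14 & 1 & 6 & -1 & -6 & -7 & 1 & 3 & 3\\
18 & 1 & -1 & 7 & -7 & 0 & 0 & 0 & 0\\
42 & 1 & -1 & -1 & 1 & 0 & 2y_i & 8-2y_i-2y_i^2 & 2y_i^2-8
\end{array}
\]

We have eight symmetric relations and eight subspaces. By Lemma~\ref{count}, the $R_i$ form a symmetric scheme, and the table shows that its splitting field is $\bQ(y_1,y_2,y_3)$. The polynomial $Y^3-6Y+2$ is irreducible by Eisenstein's criterion. Its discriminant $756=6^2\cdot21$ is not a square, so its Galois group is $S_3$. Finally, $R_5$ has eight distinct eigenvalues, and so it generates the Bose--Mesner algebra. \eop

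\noindent{\bf Proof of Theorem~\ref{main2}.} Choose $M\geq2$ and $r\geq1$ such that $A$ is a homomorphic image of $(\bZ_M)^r$. Put $m=2M$, and choose a prime $n>m+1$. By Dirichlet's theorem there are distinct primes $p_1,\ldots,p_r\equiv1\pmod n$. Let $\cX_i^+$ be the symmetric scheme obtained from the matrix of Lemma~\ref{matrix} with $q=p_i$, and let $K_i$ be its splitting field. Let $\beta_i$ be as in Lemma~\ref{kummer}.

By Proposition~\ref{dickson}, part (ii), the field $K_i\Qab$ contains an element $\theta$ with $\theta^m=p_i^{ms/2}\beta_i^{\,m-2}$. The element $z=p_i^{s/2}\beta_i/\theta$ then satisfies $z^{2M}=\beta_i^2$, that is, $z^M=\pm\beta_i$. Since $\Qab$ contains all roots of unity, $K_i\Qab$ contains the $M$-th roots of $\beta_i$.

The direct product of the $\cX_i^+$ is a symmetric scheme, whose relations are the Kronecker products of the relations of the factors. Its splitting field is $K=K_1\cdots K_r$. By Lemma~\ref{kummer}, the group
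\[ \Gal(K\Qab/\Qab)\cong\Gal(K/K\cap\Qab) \]
maps onto $(\bZ_M)^r$, and hence onto $A$. This group is the commutator subgroup of $\Gal(K/\bQ)$. \eop

\noindent{\bf Remark 1.} There is a slightly smaller example, on $165$ points. Take $q=11$, $n=5$, $m=3$ and $a=(0,1,2)^\top$. Then $H_\chi=11\,J(1,1)$, which by (\ref{stick}) has valuation $1$ or $2$ at each prime above $11$. So $X^3-H_\chi$ is irreducible over $\bQ(\zeta_5)$. This field contains no primitive cube root of unity, so a root of $X^3-H_\chi$ generates a non-normal extension of it. By Proposition~\ref{dickson}, part (ii), the scheme $\cX^+$ has a non-cyclotomic eigenvalue.

\medskip
\noindent{\bf Remark 2.} The group $S_3$ has trivial center. By Theorem~\ref{mune}, the Krein parameters of the scheme in Theorem~\ref{main1} generate its whole splitting field, so they are not all cyclotomic either. Indeed, if $E$ is the primitive idempotent belonging to $y_i$, the table gives $q_{EE}^{E}=26/3+2y_i$.

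\medskip
\noindent{\bf Remark 3.} The group ${\rm AGL}(1,q)^s\times\bZ_n$ acts on $\Omega$ by
\[ (i,x,u)\mapsto\Bigl(i,\ (\lambda_tx_t+b_t)_t,\ u+c+\sum_ta_{it}\log\lambda_t\Bigr). \]
Its orbits on pairs are the relations of $\cX$, split according to the value of $i$. The scheme $\cX$ is the fusion of this coherent configuration by the shift $i\mapsto i+1$. If a permutation of $\Omega$ induced this shift on the orbits, then $\cX$ would come from a group and its eigenvalues would be cyclotomic.

\medskip
\noindent{\bf Remark 4.} All the schemes constructed here are imprimitive, and their splitting fields have metabelian Galois groups. We do not know whether a primitive scheme can have non-cyclotomic eigenvalues, or whether the Galois group of a splitting field can be nonsolvable. In particular, our results leave open the question for pseudocyclic schemes, and for the schemes of prime order studied in \cite{hu}.

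\begin{thebibliography}{99}

\bibitem{bi} E. Bannai and T. Ito, {\it Algebraic Combinatorics I: Association Schemes}, Benjamin/Cummings, Menlo Park, 1984.

\bibitem{bew} B. C. Berndt, R. J. Evans and K. S. Williams, {\it Gauss and Jacobi Sums}, Wiley, New York, 1998.

\bibitem{dmm} E. R. van Dam, W. J. Martin and M. Muzychuk, Uniformity in association schemes and coherent configurations: cometric Q-antipodal schemes and linked systems, {\it J. Combin. Theory Ser. A} {\bf 120} (2013), 1401--1439.

\bibitem{hu} A. Hanaki and K. Uno, Algebraic structure of association schemes of prime order, {\it J. Algebraic Combin.} {\bf 23} (2006), 189--195.

\bibitem{hm} A. Herman and R. Maleki, The search for small association schemes with noncyclotomic eigenvalues, {\it Ars Math. Contemp.} {\bf 23} (2023).

\bibitem{hi} D. G. Higman, Coherent configurations, Part II: Weights, {\it Geom. Dedicata} {\bf 5} (1976), 413--424.

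\bibitem{hx1} H. D. L. Hollmann and Q. Xiang, A class of permutation polynomials of $\bF_{2^m}$ related to Dickson polynomials, {\it Finite Fields Appl.} {\bf 11} (2005), 111--122.

\bibitem{hx2} H. D. L. Hollmann and Q. Xiang, Pseudocyclic association schemes arising from the actions of ${\rm PGL}(2,2^m)$ and ${\rm P\Gamma L}(2,2^m)$, {\it J. Combin. Theory Ser. A} {\bf 113} (2006), 1008--1018.

\bibitem{kmpwz} M. Klin, M. Muzychuk, C. Pech, A. Woldar and P.-H. Zieschang, Association schemes on 28 points as mergings of a half-homogeneous coherent configuration, {\it European J. Combin.} {\bf 28} (2007), 1994--2025.

\bibitem{mt} W. J. Martin and H. Tanaka, Commutative association schemes, {\it European J. Combin.} {\bf 30} (2009), 1497--1525.

\bibitem{mu} A. Munemasa, Splitting fields of association schemes, {\it J. Combin. Theory Ser. A} {\bf 57} (1991), 157--161.

\end{thebibliography}

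\end{document}
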